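\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{\Large\bf A Brenier theorem for first order Mean Field Games with local coupling: Riemannian and sub-Riemannian case}
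\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Equilibria of first order Mean Field Games with local coupling are constructed as probability measures on curves. The construction does not tell whether this measure is unique, or whether agents with the same initial state follow the same curve. We answer both questions affirmatively for quadratic Hamiltonians, in every dimension and without pointwise bounds on the density. Our first result concerns $\R^n$ and compact Riemannian manifolds. If the initial density has finite entropy, then the equilibrium is unique and is induced by a flow of injective maps. This holds for every convex congestion cost, density constraints included, and for every convex terminal condition, the planning problem included. Our second result concerns regular data in Carnot groups, in the periodic Heisenberg group and in compact contact manifolds. We solve the Mean Field Game system and represent the density as the push-forward of the initial one through the optimal flow. When the coupling grows at least linearly, we also prove that the optimal trajectory is unique for almost every initial state.
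\end{abstract}

\noindent{\bf Keywords}: Mean Field Games, local coupling, pure equilibria, Monge problem, continuity equation, entropy, Heisenberg group, Carnot groups.

\noindent{\bf 2020 AMS Subject classification:} 49N80, 35Q89, 49Q22, 53C17.

\section{Introduction}
Mean Field Games (briefly, MFG), introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC}, describe the Nash equilibria of a continuum of agents. In a first order game the dynamics contain no noise. This paper asks whether the equilibrium is deterministic too, when each agent pays for the density of the population at its own position.

The model system is
\begin{equation}\label{MFG}
\left\{\begin{array}{lll}
(i)&-\partial_tu+\frac12|D_\cH u|^2=f(x,t,m)&\quad\textrm{in }M\times(0,T)\\[2pt]
(ii)&\partial_tm-\diver_\cH(mD_\cH u)=0&\quad\textrm{in }M\times(0,T)\\[2pt]
(iii)&m(x,0)=m_0(x),\quad u(x,T)=g(x)&\quad\textrm{on }M.
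\end{array}\right.
\end{equation}
Here $X_1,\dots,X_k$ are vector fields on a manifold $M$, $D_\cH u=(X_1u,\dots,X_ku)$ and $\diver_\cH v=\diver(\sum_iv_iX_i)$. The coupling $f$ is a nondecreasing function of the value $m(x,t)$. An agent moves according to
\begin{equation}\label{dyn}
\dot\gamma(t)=\sum_{i=1}^k\alpha_i(t)X_i(\gamma(t))
\end{equation}
and, from time $t$ on, pays
\begin{equation}\label{cost}
J^m_t(\gamma):=\int_t^T\Big[\frac12|\alpha(\tau)|^2+f\big(\gamma(\tau),\tau,m(\gamma(\tau),\tau)\big)\Big]d\tau+g(\gamma(T)).
\end{equation}
In the Lagrangian formulation, an equilibrium is a probability measure $\eta$ on curves. It is \emph{pure} if it assigns a single curve $\gamma_x$ to $m_0$-a.e.\ initial state $x$. In that case
\begin{equation}\label{push}
m_t=\Phi_t\#m_0,\qquad\textrm{where }\Phi_t(x):=\gamma_x(t).
\end{equation}
When $f=0$ and the final distribution is prescribed, uniqueness and purity amount to the existence and uniqueness of optimal transport maps, proved by Brenier \cite{Br91} and McCann \cite{McC}.

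For regularizing nonlocal couplings, formula \eqref{push} is known in the Euclidean case \cite{C} and for some degenerate dynamics \cite{AMMT,MMMT}; see also \cite{Cab} for pairwise interactions. Mannucci, Marchi and Tchou \cite{MMT} treated such couplings in the Heisenberg group, with and without periodicity. They obtained a measure on optimal curves, and left open both \eqref{push} and the uniqueness of optimal trajectories for a.e.\ initial state.

For local couplings the question is not settled even in the Euclidean space. Weak solutions were constructed in \cite{C15,CG} (see \cite{GU} for a recent extension), under a density constraint in \cite{CMS}, and for the planning problem in \cite{OPS}. Their Lagrangian description \cite{C15,CMS,OPS,San} comes from the superposition principle, which gives neither uniqueness nor purity. To our knowledge, a flow has been obtained only in dimension one \cite{CMP,Mu26}, and for classical solutions, which are known to exist for couplings that prevent vacuum \cite{Mu22,Po}.

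There are two obstacles. $(i)$ The running cost is only defined almost everywhere. Hence the semiconcavity of $u$ and the Cauchy--Lipschitz theorem for the Hamiltonian system, on which the nonlocal theory rests, are not available. $(ii)$ The estimate $\sqrt m\,D^2u\in L^2$ of Graber and M\'esz\'aros \cite{GM} degenerates in the vacuum, and it requires smooth data. Hence the theory of flows of \cite{DL,A} does not apply directly.

We prove two theorems. Theorem \ref{thm:R} deals with $\R^n$ and compact Riemannian manifolds. It gives uniqueness, purity and non crossing of the trajectories for every initial density of finite entropy. The congestion cost needs no strict convexity and no growth condition, and the terminal cost needs no regularity. Theorem \ref{thm:S} deals with a class of degenerate structures which contains both geometries of \cite{MMT} and all Carnot groups. For regular data it gives a weak solution of \eqref{MFG}, a unique equilibrium and formula \eqref{push}. If $f$ grows at least linearly, it also gives a.e.\ uniqueness of the optimal trajectories. No assumption on abnormal curves is made.

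The mechanism is the following. We smooth the population at scale $\sqrt s$. The congestion cost increases by $O(s)$ at most, while the kinetic energy decreases by the variance of the velocities of neighbouring agents. By optimality, this variance is $O(s)$ at every scale. Two curves which meet and then separate must cross infinitely many scales in finite time, and they produce too much variance. For rough data this argument fails at $t=0$. There we show that any splitting of mass forces the entropy to drop instantaneously by a fixed amount, which contradicts its lower semicontinuity.

Several tools have earlier sources. Comparison with translated solutions goes back to Brenier \cite{Br99} and was used for MFG in \cite{CMS,PS,GM}; our variance bound is a Lagrangian counterpart of the estimate in \cite{GM}. Running the heat flow for a time which depends on $t$ is the device used in \cite{DS,BM} to prove convexity of the entropy. We keep the term lost there in the contraction estimate, and we use it to control pairs of trajectories. Summing over scales is in the spirit of \cite{CDL,BJ}. The formula for $D_\cH P_s$ in Proposition \ref{prop:smooth} is of Bismut type; see \cite{Hsu} and, for degenerate structures, \cite{Bau}.

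The results have some limits. We only treat quadratic Hamiltonians, and we do not treat initial densities of infinite entropy. In the degenerate case we need $m_0\in W^{2,q}$ and a coercive local coupling. Thus Theorem \ref{thm:S} answers the question of \cite{MMT} for local couplings, but it does not contain the purely nonlocal setting of that paper.

Section \ref{sec:pre} describes the state spaces and the smoothing operators. Section \ref{sec:main} states the assumptions and the results. Section \ref{sec:crit} contains a non crossing criterion for general measures on curves. The two theorems are proved in Sections \ref{sec:R} and \ref{sec:S}. The appendices contain the construction of the smoothing operators and the verification of the examples.

\medskip
\noindent\underline{Notations.} $\cP(X)$ is the set of Borel probability measures on $X$, with the narrow topology, and $\#$ denotes the push-forward. We identify an absolutely continuous measure with its density. We set $\Ent(m):=\int m\log m\,dx$, and $\Ent(m):=+\infty$ if $m$ has no density. $W_2$ is the quadratic Wasserstein distance and $q':=q/(q-1)$. Constants $C$ may change from line to line; subscripts indicate further dependences.

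\section{Preliminaries: the state space}\label{sec:pre}
Throughout the paper $M$ is a smooth connected $n$-dimensional submanifold of some $\R^N$. We write $dx$ for its volume, $\Delta$ for its Laplace--Beltrami operator and $|x-y|$ for the distance in $\R^N$. By Nash's theorem, every compact Riemannian manifold is of this form. The fields $X_i$ are smooth, and one of the following conditions holds.
\begin{itemize}
\item[(G)] $M$ is a Carnot group with law $\oplus$, identified with $\R^n$ by exponential coordinates, and $X_1,\dots,X_k$ is a left-invariant basis of the first layer.
\item[(C)] $M$ is compact without boundary, and there are differential operators $T_{ij}$ of order at most one, with smooth coefficients, such that
\begin{equation}\label{comm}
X_i\Delta-\Delta X_i=\sum_{j=1}^kT_{ij}X_j,\qquad i=1,\dots,k.
\end{equation}
\end{itemize}

\begin{example}\label{ex:geo}
The following structures are covered (see Appendix \ref{app:ex}).
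\begin{itemize}
\item[(a)] \emph{The Riemannian case}: $M=\R^n$ or $M$ is compact, and $X_1,\dots,X_N$ are the orthogonal projections on $TM$ of the coordinate vectors of $\R^N$. Then $D_\cH$ is the gradient $\nabla$.
\item[(b)] The Heisenberg group ${\mathbb H}^1$ and the Heisenberg torus ${\mathbb Z}^3\backslash{\mathbb H}^1$ of \cite{MMT}.
\item[(c)] Every compact manifold with a contact form and a metric on its kernel.
\end{itemize}
\end{example}

\subsection{Curves and the continuity equation}
Let $\Gamma:=C([0,T];M)$ and $e_t(\gamma):=\gamma(t)$. Let $B(\gamma,r)$ be the closed ball for the uniform distance. If $\gamma$ solves \eqref{dyn} for some $L^2$ control, we denote by $\alpha^\gamma$ the control of pointwise least norm, which is Borel in $(\gamma,t)$, and we set
\[
A(\gamma):=\frac12\int_0^T|\alpha^\gamma(t)|^2dt.
\]
Otherwise $A(\gamma):=+\infty$. The action $A$ is lower semicontinuous, and $\{A\le c,\ \gamma(0)\in K\}$ is compact when $K$ is compact. We write $\Gamma_K$ for the set of curves of finite action with values in $K$. For $\eta\in\cP(\Gamma)$ we set $m^\eta_t:=e_t\#\eta$, and we call $\int A\,d\eta$ the \emph{energy} of $\eta$. Finally, $\cP_{m_0}(\Gamma):=\{\eta\in\cP(\Gamma):m_0^\eta=m_0\}$.

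An \emph{Eulerian pair} consists of $\mu\in C([0,T];\cP(M))$ and of a Borel map $v:M\times(0,T)\to\R^k$ such that $\iint|v|^2d\mu_tdt<\infty$ and, in the sense of distributions on $(0,T)$,
\begin{equation}\label{CE}
\frac d{dt}\int\phi\,d\mu_t=\int v\cdot D_\cH\phi\,d\mu_t\qquad\forall\phi\in C^\infty_c(M).
\end{equation}

\begin{lemma}\label{lem:super}
(i) For every Eulerian pair $(\mu,v)$ there is $\nu\in\cP(\Gamma)$ with $m^\nu=\mu$, concentrated on solutions of $\dot\gamma=\sum_iv_i(\gamma,t)X_i(\gamma)$. In particular $\int A\,d\nu\le\frac12\iint|v|^2d\mu_tdt$.

(ii) Let $\eta$ have finite energy, and let $v^\eta(x,t)$ be the conditional expectation of $\alpha^\gamma(t)$ given $\gamma(t)=x$. Then $(m^\eta,v^\eta)$ is an Eulerian pair and $\frac12\iint|v^\eta|^2dm^\eta_tdt\le\int A\,d\eta$. Equality holds only if $\alpha^\gamma(t)=v^\eta(\gamma(t),t)$ for $\eta\otimes dt$-a.e.\ $(\gamma,t)$.
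\end{lemma}
\begin{proof}
(i). For compact $M$ this is the superposition principle \cite[Theorem 8.2.1]{AGS} in $\R^N$. In case (G), let $\vartheta$ be a smooth function which coincides with a smooth homogeneous norm outside a compact set. The map $\iota(x):=(e^{-|x|^2}x,e^{-|x|^2},\vartheta(x))$ is a proper embedding in $\R^{n+2}$, and each $X_i\iota$ is bounded. We apply the same theorem to $\iota\#\mu_t$.

(ii). This follows from the chain rule and Jensen's inequality.
\end{proof}

\subsection{Smoothing operators}
For $s\in(0,1]$ we define $P_s\phi(x)=\int p_s(x,y)\phi(y)dy$ as follows. In case (C), $P_s:=e^{s\Delta}$. In case (G),
\[
P_s\phi(x):=\E\,\phi\big((\sqrt s\,\xi)\oplus x\big),
\]
where $\xi$ is a centered Gaussian vector in $\R^n$ with covariance $2I$. In both cases $p_s$ is smooth, positive, bounded and symmetric, with $\int p_s(x,y)dy=1$. In the Riemannian case it is the heat kernel. For a measure $m$ we set $P_sm(y):=\int p_s(x,y)dm(x)$.

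In case (C) we put $w:=1$ and $[\phi]_2:=|\Delta\phi|$. In case (G) we put
\[
w(x):=1+d_\cH(0,x)^2,\qquad[\phi]_2(x):=\sup_{|\xi|=1}\Big|\frac{d^2}{dr^2}\phi\big((r\xi)\oplus x\big)\Big|_{r=0},
\]
where $d_\cH$ is the Carnot--Carath\'eodory distance. In $\R^n$ and in ${\mathbb H}^1$, a function with bounded Euclidean Hessian satisfies $[\phi]_2\le Cw$. Note that
\begin{equation}\label{weight}
w(\gamma(t))\le C\big(w(\gamma(0))+A(\gamma)\big).
\end{equation}

The next proposition is proved in Appendix \ref{app:smooth}.

\begin{proposition}\label{prop:smooth}
For $s\in(0,1]$ and $x\in M$ there is a random pair $(Y,R)\in M\times\R^{k\times k}$, whose law is measurable in $(s,x)$, such that $Y$ has density $p_s(x,\cdot)$ and the following properties hold.
\begin{itemize}
\item[(i)] $\alpha\cdot D_\cH P_s\phi(x)=\E[R\alpha\cdot D_\cH\phi(Y)]$ for all $\alpha\in\R^k$ and $\phi\in C_c^\infty(M)$.
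\item[(ii)] $\E|R\alpha|^2\le(1+Cs)|\alpha|^2$ and $\E|R\alpha-\alpha|^2\le Cs|\alpha|^2$.
\item[(iii)] For each compact $K$ there is $c_K\in(0,1)$ such that $p_s(x,y)\ge c_Ks^{-n/2}$ whenever $x\in K$ and $|x-y|\le2c_K\sqrt s$.
\item[(iv)] If $\phi\in C^2$ and $[\phi]_2\le a_0+a_1w$ with constants $a_0,a_1\ge0$, then $|P_s\phi-\phi|\le Cs(a_0+a_1w)$. If $\phi\in W^{2,q}$ has compact support, then $\|P_s\phi-\phi\|_{L^q}\le C_\phi s$.
\end{itemize}
\end{proposition}

In the Riemannian case we also use two classical estimates, valid for $s\in(0,1]$ and for probability measures $\nu,\nu_0$ with finite second moment:
\begin{equation}\label{fisher}
\int\frac{|\nabla_yp_s(x,y)|^2}{p_s(x,y)}\,dy\le\frac Cs,
\end{equation}
\begin{equation}\label{evi}
\Ent(P_s\nu)\le\Ent(\nu_0)+\frac CsW_2^2(\nu,\nu_0).
\end{equation}
The first is obtained by integrating the Li--Yau inequality \cite{LY}. The second is the regularizing effect of the heat flow as the gradient flow of the entropy; see \cite[Chapter 11]{AGS} for $\R^n$ and \cite{DS,Er} for manifolds.

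\section{Definitions, assumptions and main results}\label{sec:main}

\begin{definition}
A measure $\eta\in\cP_{m_0}(\Gamma)$ is \emph{pure} if $\eta=\int\delta_{\gamma_x}dm_0(x)$ for a Borel map $x\mapsto\gamma_x$ with $\gamma_x(0)=x$. A pure measure is \emph{non crossing} on $I\subset[0,T]$ if there is a single set of full $m_0$-measure on which all the maps $\Phi_t(x):=\gamma_x(t)$, $t\in I$, are injective.
\end{definition}

\subsection{The Riemannian case}
As usual for variational MFG \cite{San}, the equilibria are the minimizers on $\cP_{m_0}(\Gamma)$ of
\begin{equation}\label{J}
\cJ(\eta):=\int A\,d\eta+\int_0^T\cF(t,m^\eta_t)\,dt+\cG(m^\eta_T).
\end{equation}
A minimizer is always understood to have finite cost. We assume:
\begin{itemize}
\item[(H1)] $\cF:[0,T]\times\cP(M)\to[0,+\infty]$ is Borel and, for all $s\in(0,1]$, $t$ and $m$,
\[
\cF(t,P_sm)\le\cF(t,m)+Cs\,(1+\cF(t,m));
\]
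\item[(H2)] $\cG:\cP(M)\to[0,+\infty]$ is an arbitrary function;
\item[(H3)] $m_0$ has finite second moment and $\Ent(m_0)<\infty$.
\end{itemize}

\begin{example}\label{ex:F}
Let $f\ge0$ be Borel and nondecreasing in its last variable, and set $F(x,t,z):=\int_0^zf(x,t,z')dz'$. The functional associated with \eqref{MFG} is $\cF(t,m):=\int F(x,t,m(x))dx$, extended by $+\infty$ to measures without a density. Jensen's inequality gives
\begin{equation}\label{jensen}
\int F(y,t,P_sm(y))\,dy\le\iint p_s(x,y)F(y,t,m(x))\,dy\,dx.
\end{equation}
Hence (H1) holds whenever $f$ does not depend on $x$. It also holds if $f$ is $C^2$ in $x$ with $\Delta_xf\le C(1+f)$, because then $P_s(1+f)\le e^{Cs}(1+f)$.

Other examples are the density constraint ($\cF=0$ if $m\le\bar m$ for a given constant $\bar m$, and $\cF=+\infty$ otherwise), the entropy plus a constant on compact $M$, and the Riesz energies $\iint|x-y|^{-a}dm\,dm$, $0<a<n$, on $\R^n$. All of them are convex and nonincreasing along the heat flow. Condition (H1) is stable under sums. The planning problem corresponds to $\cG=0$ at a prescribed measure and $\cG=+\infty$ elsewhere.
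\end{example}

\begin{theorem}\label{thm:R}
In the Riemannian case, assume (H1)--(H3). Then:
\begin{itemize}
\item[(i)] every minimizer of $\cJ$ is pure and non crossing on $[0,T)$;
\item[(ii)] if $\cF(t,\cdot)$ and $\cG$ are convex, then $\cJ$ has at most one minimizer;
\item[(iii)] if $\cF(t,\cdot)$ and $\cG$ are lower semicontinuous and $\cJ\not\equiv+\infty$, then $\cJ$ has a minimizer.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm:R}-(ii), let $(m,v)$ minimize
\[
{\mathcal B}(m,v):=\frac12\iint|v|^2dm_tdt+\int_0^T\cF(t,m_t)dt+\cG(m_T)
\]
among the Eulerian pairs starting from $m_0$. Then $\cJ$ has a minimizer, its curves $\gamma_x$ are integral curves of $v$, and \eqref{push} holds. Moreover, every narrowly continuous solution $\rho$ of \eqref{CE} with drift $v$ and with $0\le\rho_t\le Cm_t$ is given by $\rho_t=\Phi_t\#\rho_0$.
\end{corollary}

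\begin{remark}
On the flat torus, let $f(x,m)\ge0$ be continuous and strictly increasing in $m$, with growth $m^{q-1}$ for some $q>1$. Let $m_0$ be continuous and positive, and let $g$ be Lipschitz. Then \eqref{MFG} has a weak solution, and $(m,-Du)$ minimizes ${\mathcal B}$ for every weak solution $(u,m)$; see \cite{CG} and \cite[Section 2.2]{GM}. If $f$ is $C^2$ in $x$ and $\Delta_xf\le C(1+f)$, Corollary \ref{cor} shows that $m$ is transported by a flow of $-Du$.
\end{remark}

\begin{remark}
Some assumption on $m_0$ is necessary, since a Dirac mass may have to split. The time $T$ must be excluded in (i), as a Dirac target with $\cF=0$ shows.
\end{remark}

\subsection{The sub-Riemannian case}
Now $M$ is any structure satisfying (G) or (C). We fix $q>1$ and assume:
\begin{itemize}
\item[(H1')] $f:M\times[0,T]\times[0,\infty)\to[0,\infty)$ is continuous, nondecreasing in the last variable and $C^2$ in $x$, with
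\[
C^{-1}z^{q-1}\le f(x,t,z)\le C(1+z^{q-1}),\qquad[f(\cdot,t,z)]_2\le C(w+z^{q-1});
\]
\item[(H2')] $g\in C^2(M)$, $0\le g\le Cw$ and $[g]_2\le Cw$;
\item[(H3')] $m_0\in W^{2,q}(M)$ is a probability density with compact support.
\end{itemize}
The model is $f=z^{q-1}+V(x,t)$, with $V$ bounded, nonnegative and $[V]_2\le Cw$.

Since $m$ is only defined almost everywhere, the cost \eqref{cost} has a meaning for families of curves with a density, but not for a single curve. Let $\cA$ be the set of those $\eta\in\cP_{m_0}(\Gamma)$ which have finite energy and satisfy $m^\eta\in L^q(M\times(0,T))$. For $\eta,\nu\in\cA$ and $m=m^\eta$, the cost $J^m_0$, computed with $\alpha=\alpha^\gamma$, is well defined $\nu$-a.e. It is $\nu$-integrable by H\"older's inequality and \eqref{weight}.

\begin{definition}
Let $\eta\in\cA$ and $m=m^\eta$. A \emph{best reply} to $\eta$ is a minimizer on $\cA$ of $\nu\mapsto\int J_0^m\,d\nu$. The measure $\eta$ is an \emph{MFG equilibrium} if it is a best reply to itself.
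\end{definition}

\begin{theorem}\label{thm:S}
Assume (G) or (C), and (H1')--(H3'). Then:
\begin{itemize}
\item[(i)] There is exactly one MFG equilibrium $\eta$. It is pure and non crossing on $[0,T]$. In particular $m:=m^\eta$ satisfies \eqref{push}.
\item[(ii)] If $q\ge2$, the optimal trajectories are a.e.\ unique. Namely, for every $\nu\in\cA$ and for $\nu$-a.e.\ $\gamma$,
\[
\textrm{either}\quad\gamma=\gamma_{\gamma(0)}\qquad\textrm{or}\quad J_0^m(\gamma)>J^m_0(\gamma_{\gamma(0)}).
\]
\item[(iii)] There is $u\in L^{q'}_{loc}(M\times[0,T])$, with $D_\cH u\in L^2_{loc}$ and $0\le u\le g+\int_t^Tf(\cdot,\tau,m)d\tau$, such that $-\partial_tu+\frac12|D_\cH u|^2\le f(x,t,m)$ in the sense of distributions and, for $m_0\otimes dt$-a.e.\ $(x,t)$,
\begin{equation}\label{synth}
u(\gamma_x(t),t)=J^m_t(\gamma_x),\qquad\alpha^{\gamma_x}(t)=-D_\cH u(\gamma_x(t),t).
\end{equation}
\end{itemize}
\end{theorem}

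Point (iii) says that $(u,m)$ is a weak solution of \eqref{MFG}. The first identity in \eqref{synth} expresses equality in \eqref{MFG}-(i), together with the terminal condition, along the trajectories of the agents. The second one gives \eqref{MFG}-(ii).

\section{A non crossing criterion}\label{sec:crit}
In this section $\eta\in\cP(\Gamma)$ is any measure of finite energy; optimality plays no role. We set $m_t:=m^\eta_t$ and $\cE(t):=\int|\alpha^\gamma(t)|^2d\eta$.

Let $\sigma:[0,T]\to[0,1]$ be Lipschitz, and positive on $(0,T)$. For fixed $t$, draw $\gamma$ with law $\eta$. Then draw $(Y,R)$ as in Proposition \ref{prop:smooth}, with $x=\gamma(t)$ and $s=\sigma(t)$. The density of $Y$ and the averaged control are
\[
\mu_t:=P_{\sigma(t)}m_t,\qquad b(y,t):=\E\big[R\alpha^\gamma(t)\,\big|\,Y=y\big].
\]
We fix a Borel version of $b$ on $M\times(0,T)$. The basic quantities of the paper are
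\begin{equation}\label{Lambda}
\Lambda^\sigma(\gamma,t):=\sigma(t)|\alpha^\gamma(t)|^2+\int|\alpha^\gamma(t)-b(y,t)|^2\,p_{\sigma(t)}(\gamma(t),y)\,dy,\qquad\lambda^\sigma(t):=\int\Lambda^\sigma(\gamma,t)\,d\eta.
\end{equation}
We write $\Lambda^s$ and $\lambda^s$ when $\sigma\equiv s$. Note that $\lambda^\sigma=\lambda^s$ a.e.\ on $\{\sigma=s\}$.

\begin{lemma}\label{lem:basic}
(i) For a.e.\ $t$,
\[
\int|b|^2d\mu_t\le(1+C\sigma(t))\,\cE(t)-\frac12\lambda^\sigma(t).
\]
If $\sigma$ is constant, then $(\mu,b)$ is an Eulerian pair.

(ii) Let $K$ be compact, $\gamma,\tilde\gamma\in\Gamma_K$ and $z:=\gamma-\tilde\gamma$. For a.e.\ $t$ such that $|z(t)|\le c_K\sqrt{\sigma(t)}$,
\begin{equation}\label{two}
|\dot z(t)|^2\le C_K\big(\Lambda^\sigma(\gamma,t)+\Lambda^\sigma(\tilde\gamma,t)\big).
\end{equation}
\end{lemma}
\begin{proof}
(i). Write $\alpha=\alpha^\gamma(t)$. Since $b(Y,t)$ is a conditional expectation,
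\[
\int|b|^2d\mu_t=\E|R\alpha|^2-\E|R\alpha-b(Y,t)|^2\le\E|R\alpha|^2+\E|R\alpha-\alpha|^2-\frac12\E|\alpha-b(Y,t)|^2.
\]
The inequality follows from Proposition \ref{prop:smooth}-(ii). If $\sigma\equiv s$, Proposition \ref{prop:smooth}-(i) gives
\[
\frac d{dt}\int\phi\,d\mu_t=\frac d{dt}\int P_s\phi(\gamma(t))\,d\eta=\E[R\alpha\cdot D_\cH\phi(Y)]=\int b\cdot D_\cH\phi\,d\mu_t.
\]

(ii). Write $\tilde\alpha=\alpha^{\tilde\gamma}(t)$ and $s=\sigma(t)$. The set $U:=\{y\in M:|y-\gamma(t)|\le c_K\sqrt s\}$ has volume at least $s^{n/2}/C_K$. On $U$, both $p_s(\gamma(t),\cdot)$ and $p_s(\tilde\gamma(t),\cdot)$ are at least $c_Ks^{-n/2}$. Averaging over $y\in U$ the inequality $|\alpha-\tilde\alpha|^2\le2|\alpha-b(y,t)|^2+2|\tilde\alpha-b(y,t)|^2$, we bound $|\alpha-\tilde\alpha|^2$ by the right-hand side of \eqref{two}. The fields $X_i$ are bounded and Lipschitz on $K$, so
\begin{equation}\label{zdot}
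|\dot z|\le C_K\big(|\alpha-\tilde\alpha|+|z|\,|\alpha|\big).
\end{equation}
Since $|z|^2|\alpha|^2\le s|\alpha|^2\le\Lambda^\sigma(\gamma,t)$, we obtain \eqref{two}.
\end{proof}

\begin{proposition}\label{prop:crit}
Let $I\subset[0,T]$ be a compact interval, and assume that
\begin{equation}\label{var}
\int_I\lambda^s(t)\,dt\le C_0s\qquad\forall s\in(0,1].
\end{equation}
\begin{itemize}
\item[(i)] There is a Borel set $\Gamma^*$ with $\eta(\Gamma^*)=1$ such that any two curves of $\Gamma^*$ which meet at some time of $I$ coincide on $I$.
\item[(ii)] Suppose $I=[0,T]$. Let $K$ be compact and set $r_j:=c_K2^{-j}$. For every $\varepsilon>0$ there is $\delta>0$ such that
\[
\eta\big\{\gamma\in\Gamma_K:\ \eta(B(\gamma,r_j))<\delta r_j^n\big\}\le\varepsilon\qquad\forall j\ge1.
\]
\end{itemize}
\end{proposition}
\begin{proof}
For $i\ge1$ set $\Theta_i(\gamma):=4^i\int_I\Lambda^{4^{-i}}(\gamma,t)dt$, so that $\int\Theta_i\,d\eta\le C_0$. Let $\gamma,\tilde\gamma\in\Gamma_K$ and $z=\gamma-\tilde\gamma$. We claim that, for all integers $j,L\ge1$,
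\begin{equation}\label{scales}
\min_I|z|\le r_{j+L}\ \textrm{ and }\ \max_I|z|\ge r_j\quad\Longrightarrow\quad L^2\le C_K\sum_{i=j}^{j+L-1}\big(\Theta_i(\gamma)+\Theta_i(\tilde\gamma)\big).
\end{equation}
Indeed, for each $i$ in the sum there is an open interval $I_i\subset I$ on which $r_{i+1}<|z|<r_i$, and at whose endpoints $|z|$ takes the two values $r_{i+1}$ and $r_i$. These intervals are disjoint. By the Cauchy--Schwarz inequality and \eqref{two},
\[
\frac{r_{i+1}^2}{|I_i|}\le\int_{I_i}|\dot z|^2dt\le C_K4^{-i}\big(\Theta_i(\gamma)+\Theta_i(\tilde\gamma)\big).
\]
Since $\sum_i|I_i|\le T$, we have $\sum_i|I_i|^{-1}\ge L^2/T$. This proves \eqref{scales}.

(i). Let $\Gamma^*$ be the set of curves of finite action such that $\sum_ii^{-2}\Theta_i(\gamma)<\infty$. It has full measure. For $i\le j+L-1$ we have $L^{-2}\le j^2i^{-2}$. Hence, by dominated convergence for series,
\[
\lim_{L\to\infty}\frac1{L^2}\sum_{i=j}^{j+L-1}\Theta_i(\gamma)=0\qquad\forall\gamma\in\Gamma^*,\ j\ge1.
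\]
Suppose that two curves of $\Gamma^*$ meet at a time of $I$ and do not coincide on $I$. Then, for suitable $K$ and $j$, the hypothesis of \eqref{scales} holds for every $L$. This is a contradiction.

(ii). Fix $L$, and partition $K$ into at most $C_Kr_{j+L}^{-n}$ Borel sets $Q$ of diameter at most $r_{j+L}$. Let $\eta_Q$ be the restriction of $\eta$ to $\{\gamma\in\Gamma_K:\gamma(0)\in Q\}$, and let $a_Q$ be its mass. Both marginals of $\pi:=\sum_{a_Q>0}a_Q^{-1}\eta_Q\otimes\eta_Q$ are bounded by $\eta$. Thus \eqref{scales} and Markov's inequality give
\[
\pi\{\|\gamma-\tilde\gamma\|_\infty>r_j\}\le C_KC_0/L.
\]
Consequently, the curves $\gamma\in\Gamma_K$ with $\eta_Q(B(\gamma,r_j))<a_Q/2$, where $Q$ is the cell of $\gamma(0)$, have total mass at most $2C_KC_0/L$. The cells with $a_Q<2\delta r_j^n$ carry a mass at most $2C_K2^{nL}\delta$. Every remaining curve of $\Gamma_K$ satisfies $\eta(B(\gamma,r_j))\ge\delta r_j^n$. We choose first $L$ large and then $\delta$ small.
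\end{proof}

\section{Proof of Theorem \ref{thm:R}}\label{sec:R}
We are in the Riemannian case, and we keep the notation of Section \ref{sec:crit}. To preserve $m_0$ and $m_T$ we take $\sigma(0)=\sigma(T)=0$, with $P_0$ the identity. The variation of $\sigma$ produces an additional drift, so we set
\[
v:=b-\dot\sigma\,\nabla\log\mu,\qquad h(t):=\Ent(\mu_t).
\]

\begin{lemma}\label{lem:heat}
Let $\eta\in\cP_{m_0}(\Gamma)$ have finite energy. Then $(\mu,v)$ solves \eqref{CE}, the function $h$ is locally absolutely continuous on $(0,T)$ and, for a.e.\ $t$,
\begin{align}
\int|v|^2d\mu_t&\le(1+C\sigma)\,\cE-\frac14\lambda^\sigma+C\frac{\dot\sigma^2}\sigma,\label{I}\\
\int|v|^2d\mu_t&\le(1+C\sigma)\,\cE-\frac12\lambda^\sigma-2\dot\sigma\dot h.\label{II}
\end{align}
\end{lemma}
\begin{proof}
When we differentiate $\int P_{\sigma(t)}\phi(\gamma(t))d\eta$, we get the term computed in Lemma \ref{lem:basic} and the term $\dot\sigma\int\Delta\phi\,d\mu_t=-\dot\sigma\int\nabla\phi\cdot\nabla\mu_t\,dy$. This proves \eqref{CE}. Set
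\[
{\mathcal I}:=\int\frac{|\nabla\mu_t|^2}{\mu_t}\,dy,\qquad\kappa:=\int b\cdot\nabla\mu_t\,dy.
\]
By \eqref{fisher} and convexity, ${\mathcal I}\le C/\sigma$. Moreover
\begin{equation}\label{expand}
\int|v|^2d\mu_t=\int|b|^2d\mu_t-2\dot\sigma\kappa+\dot\sigma^2{\mathcal I}.
\end{equation}
With $\alpha=\alpha^\gamma(t)$ and $p=p_{\sigma(t)}(\gamma(t),y)$, we have
\[
\kappa=\iint(b-\alpha)\cdot\nabla_yp\,dy\,d\eta+\int\alpha\cdot\Big(\int\nabla_yp\,dy\Big)d\eta.
\]
The vector $\int\nabla_yp\,dy\in\R^N$ is bounded, because its components are $-\int p\,\diver X_i\,dy$. So \eqref{fisher} and the inequality $\sigma\cE\le\lambda^\sigma$ give $|\kappa|\le C(\lambda^\sigma/\sigma)^{1/2}$. Now \eqref{I} follows from \eqref{expand}, Lemma \ref{lem:basic}-(i) and Young's inequality.

We next show that
\begin{equation}\label{chain}
\dot h=\int v\cdot\nabla\mu_t\,dy=\kappa-\dot\sigma\,{\mathcal I}.
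\end{equation}
Let $t$ range in a compact subset of $(0,T)$. The density $\mu_t(y)=\int p_{\sigma(t)}(\gamma(t),y)d\eta$ is smooth in $y$ and absolutely continuous in $t$, with $|\partial_t\mu|\le C(1+\cE^{1/2})$ and $|\log\mu_t(y)|\le C(1+|y|^2)$. Hence, for $\chi\in C_c^\infty(M)$,
\[
\frac d{dt}\int\chi\,\mu\log\mu\,dy=\int\chi\,v\cdot\nabla\mu\,dy+\int(1+\log\mu)\,\nabla\chi\cdot v\,d\mu_t.
\]
If $M$ is compact, we take $\chi=1$. In $\R^n$ we take $\chi=\chi_0(\cdot/r)$, with $\chi_0=1$ on the unit ball. The last term is then bounded by $C\int_{|y|\ge r}(1+|y|)|v|\,d\mu_t$. This tends to zero in $L^1(dt)$ as $r\to\infty$, by \eqref{I} and because the second moments of $\mu_t$ are bounded. This proves \eqref{chain}.

By \eqref{chain}, $-2\dot\sigma\kappa+\dot\sigma^2{\mathcal I}=-2\dot\sigma\dot h-\dot\sigma^2{\mathcal I}$. Together with \eqref{expand} and Lemma \ref{lem:basic}-(i), this gives \eqref{II}.
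\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R}]
(i). Let $\eta$ be a minimizer. For every $\sigma$ as above we have
\begin{equation}\label{min}
\int_0^T\!\!\int|v|^2d\mu_tdt\ge\int_0^T\cE\,dt-C\max\sigma.
\end{equation}
Indeed, if the left-hand side is finite, then $(\mu,v)$ is an Eulerian pair with $\mu_0=m_0$ and $\mu_T=m_T$. Lemma \ref{lem:super}-(i) gives a competitor with the same terminal cost as $\eta$. By (H1), its congestion cost exceeds that of $\eta$ by at most $C\max\sigma$. So \eqref{min} follows from minimality.

\emph{Step 1: interior times.} Let $I\subset(0,T)$ be a compact interval. Take a Lipschitz function $\zeta:[0,T]\to[0,1]$ which equals $1$ on $I$ and vanishes exactly at $0$ and $T$. For $\sigma=s\zeta^2$ we have $\dot\sigma^2/\sigma=4s\dot\zeta^2$. Thus \eqref{I} and \eqref{min} give \eqref{var}. We apply Proposition \ref{prop:crit}-(i) to a sequence of intervals exhausting $(0,T)$. We obtain a set $\Gamma^*$ of full measure, made of curves of finite action, such that
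\begin{equation}\label{interior}
\gamma,\tilde\gamma\in\Gamma^*,\quad\gamma\ne\tilde\gamma\qquad\Longrightarrow\qquad\gamma(t)\ne\tilde\gamma(t)\quad\forall t\in(0,T).
\end{equation}

\emph{Step 2: an estimate near $t=0$.} Fix $0<\tau\le\min\{1,T/2\}$ and $\varepsilon\in(0,1]$, and choose
\[
\sigma(t):=\varepsilon t\quad\textrm{on }[0,\tau],\qquad\sigma(t):=\varepsilon\tau\Big(\frac{T-t}{T-\tau}\Big)^2\quad\textrm{on }[\tau,T].
\]
Since $W_2^2(m_t,m_0)\le t\int_0^t\cE$, estimate \eqref{evi} gives $h(t)\le\Ent(m_0)+C\varepsilon^{-1}\int_0^t\cE$ for $t\le\tau$. Hence $\limsup_{t\to0}h(t)\le\Ent(m_0)$.

We integrate \eqref{II} on $(t_0,\tau)$ and let $t_0\to0$. We integrate \eqref{I} on $(\tau,T)$, where $\dot\sigma^2/\sigma\le C\varepsilon\tau$. Adding the two inequalities and using \eqref{min}, we get
\[
\frac14\int_0^T\lambda^\sigma dt\le2\varepsilon\big[\Ent(m_0)-\Ent(P_{\varepsilon\tau}m_\tau)\big]+C\varepsilon\tau.
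\]
Now $W_2(P_{\varepsilon\tau}m_\tau,m_0)\le C\sqrt\tau$. The entropy is lower semicontinuous for $W_2$, and it is finite at $m_0$. Therefore
\begin{equation}\label{omega}
\int_0^\tau\lambda^\sigma dt\le\varepsilon\,\omega(\tau),\qquad\textrm{where $\omega$ is independent of $\varepsilon$ and }\lim_{\tau\to0}\omega(\tau)=0.
\end{equation}

\emph{Step 3: no splitting at $t=0$.} Disintegrate $\eta=\int\eta_x\,dm_0(x)$ with respect to $e_0$, and set $\pi:=\int\eta_x\otimes\eta_x\,dm_0(x)$. Both marginals of $\pi$ are equal to $\eta$. Fix a compact set $K$. Let $S$ be the set of pairs of distinct curves of $\Gamma^*\cap\Gamma_K$ with the same initial point.

Let $(\gamma,\tilde\gamma)\in S$ and $z=\gamma-\tilde\gamma$. By \eqref{interior}, $z(\tau)\ne0$, so $|z(\tau)|>c_K\sqrt{\varepsilon\tau}$ for all small $\varepsilon$. On the other hand $|z(t)|^2\le t\int_0^t|\dot z|^2=o(t)$ as $t\to0$. Hence, for small $\varepsilon$, there is a first time $t^*\in(0,\tau)$ at which $|z(t^*)|=c_K\sqrt{\varepsilon t^*}$. Inequality \eqref{two} applies on $(0,t^*)$ and gives
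\[
c_K^2\,\varepsilon=\frac{|z(t^*)|^2}{t^*}\le\int_0^{t^*}|\dot z|^2dt\le C_K\int_0^\tau\big(\Lambda^\sigma(\gamma,t)+\Lambda^\sigma(\tilde\gamma,t)\big)dt.
\]
We divide by $\varepsilon$ and let $\varepsilon\to0$ along a sequence. Fatou's lemma and \eqref{omega} yield $\pi(S)\le C_K\,\omega(\tau)$. The set $S$ does not depend on $\tau$, so $\pi(S)=0$.

Since $K$ is arbitrary, $\pi$ is concentrated on the diagonal. This means that $\eta_x$ is a Dirac mass for $m_0$-a.e.\ $x$, so $\eta$ is pure. It is non crossing on $[0,T)$ by \eqref{interior}.

(ii). If $\eta^1$ and $\eta^2$ are minimizers, so is their average. By (i), $\frac12(\eta^1_x+\eta^2_x)$ is a Dirac mass for $m_0$-a.e.\ $x$. Hence $\eta^1=\eta^2$.

(iii). A minimizing sequence has bounded energy and a fixed initial marginal, so it is tight. The functional $\cJ$ is lower semicontinuous by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
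By Lemma \ref{lem:super}, $\inf{\mathcal B}=\inf\cJ$. So every measure with marginals $m_t$ which is concentrated on integral curves of $v$ minimizes $\cJ$. Such a measure exists, and it is the unique minimizer $\eta$. This proves the first assertion.

The measures $\rho/C$ and $m-\rho/C$ are nonnegative solutions of \eqref{CE}, and their masses are constant in time. After normalization, Lemma \ref{lem:super}-(i) represents them by nonnegative measures $\nu^1$ and $\nu^2$ on integral curves of $v$. Then $\nu^1+\nu^2=\eta$. Hence $\gamma=\gamma_{\gamma(0)}$ for $\nu^1$-a.e.\ $\gamma$, which gives $\rho_t=\Phi_t\#\rho_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:S}}\label{sec:S}
In a degenerate structure the drift $\dot\sigma\,\nabla\log\mu$ is not admissible. We therefore keep $\sigma$ constant, and we use (H3') to restore the initial condition. Let $\cJ$ be the functional \eqref{J}, with $\cF$ as in Example \ref{ex:F} and $\cG(m)=\int g\,dm$. It is finite exactly on $\cA$.

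\begin{lemma}\label{lem:pot}
The MFG equilibria are the minimizers of $\cJ$, and at least one exists.
\end{lemma}
\begin{proof}
The set $\cA$ is convex, and $\cJ$ is convex on it. Let $\eta,\nu\in\cA$ and $m=m^\eta$. By dominated convergence, the right derivative of $\theta\mapsto\cJ((1-\theta)\eta+\theta\nu)$ at $0$ is $\int J^m_0\,d(\nu-\eta)$. This proves the first assertion.

The set $\cA$ contains the measure under which all agents stay at rest. A minimizing sequence is tight, and its densities are bounded in $L^q$. We conclude by the lower semicontinuity of $A$ and $g$ and by the weak lower semicontinuity of $m\mapsto\iint F(x,t,m)$.
\end{proof}

From now on $\eta$ is an equilibrium and $m=m^\eta$. We fix a Borel version of $\bar f(x,t):=f(x,t,m(x,t))$, which belongs to $L^\infty+L^{q'}$. We set $\ell_0:=\int J^m_0\,d\eta$ and, for an Eulerian pair with $\mu\in L^q$,
\[
\ell(\mu,v):=\iint\Big(\frac12|v|^2+\bar f\Big)\mu\,dx\,dt+\int g\,d\mu_T.
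\]

\begin{lemma}\label{lem:repair}
Let $(\mu,v)$ be an Eulerian pair with $\mu\in L^q(M\times(0,T))$ and $\mu_0\in L^q(M)$. Then
\[
\ell(\mu,v)\ge\ell_0-C\|\mu_0-m_0\|_{L^q}.
\]
\end{lemma}
\begin{proof}
Let $\nu$ be given by Lemma \ref{lem:super}-(i). Multiply $\nu$ by the weight $\min\{1,m_0/\mu_0\}(\gamma(0))$. This does not increase its cost, since $J_0^m\ge0$. Then add agents at rest with density $(m_0-\mu_0)_+$. The resulting measure belongs to $\cA$, so
\[
\ell_0\le\ell(\mu,v)+\int(m_0-\mu_0)_+\Big(\int_0^T\bar f\,dt+g\Big)dx.
\]
We conclude by H\"older's inequality on the compact set $\supp m_0$.
\end{proof}

Let $\mu=P_sm$, $b$ and $\lambda^s$ be the objects associated with $\eta$ and $\sigma\equiv s$ in Section \ref{sec:crit}. By (H1') and Proposition \ref{prop:smooth}-(iv),
\[
P_sF(\cdot,t,z)\le F(\cdot,t,z)+Cs(wz+z^q).
\]
By \eqref{weight}, $\int w\,dm_t$ is bounded in $t$. So the convexity of $F$, inequality \eqref{jensen} and assumptions (H2')--(H3') give
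\begin{equation}\label{three}
\begin{gathered}
\iint\bar f\,(\mu-m)\,dx\,dt\le\iint\big(F(x,t,\mu)-F(x,t,m)\big)dx\,dt\le Cs,\\
\int g\,d(\mu_T-m_T)\le Cs,\qquad\|\mu_0-m_0\|_{L^q}\le Cs.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:reply}
Let $\eta'$ be a best reply to $\eta$, and set $m':=m^{\eta'}$ and $v':=v^{\eta'}$. Then $\alpha^\gamma(t)=v'(\gamma(t),t)$ for $\eta'\otimes dt$-a.e.\ $(\gamma,t)$, and
\begin{equation}\label{key}
\int_0^T\lambda^s\,dt+\iint_{\{m'>0\}}|b-v'|^2\mu\,dx\,dt\le Cs\qquad\forall s\in(0,1].
\end{equation}
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:repair} and \ref{lem:super}-(ii), $\ell_0\le\ell(m',v')\le\int J^m_0\,d\eta'=\ell_0$. So equality holds, and this gives the first assertion.

By \eqref{three} and Lemma \ref{lem:basic}-(i),
\[
\ell(\mu,b)\le\ell_0+Cs-\frac14\int_0^T\lambda^sdt.
\]
For $\theta\in(0,1)$, define an Eulerian pair by $\mu^\theta:=(1-\theta)m'+\theta\mu$ and $\mu^\theta v^\theta:=(1-\theta)m'v'+\theta\mu b$. Lemma \ref{lem:repair}, \eqref{three} and the expansion of $|v^\theta|^2$ give
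\[
\ell_0-C\theta s\le\ell(\mu^\theta,v^\theta)=(1-\theta)\ell_0+\theta\,\ell(\mu,b)-\frac{\theta(1-\theta)}2\iint\frac{m'\mu}{\mu^\theta}|b-v'|^2dx\,dt.
\]
We combine the last two inequalities, divide by $\theta$ and let $\theta\to0$. Fatou's lemma gives \eqref{key}.
\end{proof}

\subsection{Purity and uniqueness of the equilibrium}
\begin{proof}[Proof of Theorem \ref{thm:S}-(i)]
Lemma \ref{lem:reply} with $\eta'=\eta$ gives \eqref{var} on $I=[0,T]$. By Proposition \ref{prop:crit}-(i), $\eta$ is concentrated on a set of curves no two of which ever meet. Hence every equilibrium is pure and non crossing on $[0,T]$. By Lemma \ref{lem:pot}, an equilibrium exists, and the average of two equilibria is an equilibrium. This average is pure, so the two equilibria coincide.
\end{proof}

\subsection{Uniqueness of the optimal trajectories}
A competing family of curves may leave the region occupied by the population, where \eqref{var} gives no information. We compare a competing curve with all the agents in a thin tube around the equilibrium curve. Proposition \ref{prop:crit}-(ii) ensures that this tube carries enough mass.

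\begin{proof}[Proof of Theorem \ref{thm:S}-(ii)]
Let $\nu\in\cA$. Replace $\gamma$ by $\gamma_{\gamma(0)}$ whenever $J^m_0(\gamma)>J^m_0(\gamma_{\gamma(0)})$, and leave the other curves unchanged. The resulting measure $\eta''$ satisfies $\eta''\le\nu+\eta$, so it belongs to $\cA$. Its cost is at most $\ell_0$, so it is a best reply. Let $\pi$ be the law of $(\gamma,\gamma')$, where $\gamma'$ has law $\eta''$ and $\gamma=\gamma_{\gamma'(0)}$. It suffices to prove that $\gamma=\gamma'$ for $\pi$-a.e.\ pair.

We apply Lemma \ref{lem:reply} to the best reply $\eta':=\frac12(\eta+\eta'')$. For $\pi$-a.e.\ pair and for a.e.\ $t$, both curves lie in $\{m'>0\}$ and use the control $v'$. With $s=4^{-j}$, define $\psi_j\ge0$ by
\[
\psi_j(y,t)^2:=\frac{{\bf 1}_{\{m'>0\}}(y,t)}s\int|\alpha^{\tilde\gamma}(t)-v'(y,t)|^2\,p_s(\tilde\gamma(t),y)\,d\eta(\tilde\gamma).
\]
Inserting $b(y,t)$ and using \eqref{key}, we see that $\psi_j$ is bounded in $L^2(dx\,dt)$. Since $q\ge2$, we have $m'\in L^2$. Therefore
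\[
\iint_{\{\psi_j>a\}}\psi_j\,m'\,dx\,dt\le C\|m'{\bf 1}_{\{\psi_j>a\}}\|_{L^2}\to0\qquad\textrm{as }a\to\infty.
\]
The convergence is uniform in $j$, because $\{\psi_j>a\}$ has volume at most $C/a^2$. Hence the functions
\[
W_j(\gamma,\gamma',t):=\psi_j(\gamma(t),t)+\psi_j(\gamma'(t),t)+|\alpha^\gamma(t)|
\]
are uniformly integrable with respect to $\pi\otimes dt$.

Fix a compact set $K$ and $\varepsilon>0$. Let $r_j$ and $\delta$ be as in Proposition \ref{prop:crit}-(ii). Let $S$ be the set of pairs of distinct curves of $\Gamma_K$ with the same initial point, and write $z=\gamma-\gamma'$. Set
\[
S_j:=\big\{(\gamma,\gamma')\in S:\ \|z\|_\infty\ge r_j,\quad\eta(B(\gamma,r_j))\ge\delta r_j^n\big\}.
\]
Then $\liminf_j\pi(S_j)\ge\pi(S)-\varepsilon$.

Consider a pair in $S_j$ and a time $t$ with $|z(t)|\le r_j$. If $\tilde\gamma\in B(\gamma,r_j)$, then $\tilde\gamma(t)$ lies within $2r_j=2c_K\sqrt s$ of both $\gamma(t)$ and $\gamma'(t)$. So $p_s(\tilde\gamma(t),\cdot)\ge c_Ks^{-n/2}$ at both points. We integrate the inequality $|\alpha^\gamma-\alpha^{\gamma'}|^2\le2|\alpha^{\tilde\gamma}-\alpha^\gamma|^2+2|\alpha^{\tilde\gamma}-\alpha^{\gamma'}|^2$ over $\tilde\gamma\in B(\gamma,r_j)$ with respect to $\eta$. Outside a $\pi\otimes dt$-negligible set, this gives
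\[
c_K^{n+1}\delta\,|\alpha^\gamma(t)-\alpha^{\gamma'}(t)|^2\le2s\big(\psi_j(\gamma(t),t)^2+\psi_j(\gamma'(t),t)^2\big).
\]
By \eqref{zdot}, it follows that $|\dot z(t)|\le C_{K,\delta}\,r_jW_j(\gamma,\gamma',t)$.

For a pair in $S$, let $t_0$ be the largest time such that $z=0$ on $[0,t_0]$. Let $t_j$ be the first time at which $|z|=r_j$. It exists for large $j$, and $t_j\to t_0$. Integrating the last inequality on $(t_0,t_j)$ and then on $S_j$, we obtain
\[
\pi(S_j)\le C_{K,\delta}\int_{S_j}\int_{t_0}^{t_j}W_j\,dt\,d\pi.
\]
The $\pi\otimes dt$-measure of the domain of integration tends to zero. By uniform integrability, $\pi(S_j)\to0$. Hence $\pi(S)\le\varepsilon$. Since $\varepsilon$ and $K$ are arbitrary, the proof is complete.
\end{proof}

\subsection{The value function and the optimal synthesis}
\begin{proof}[Proof of Theorem \ref{thm:S}-(iii)]
Let $J^s_t$ be the cost \eqref{cost} with $\bar f$ replaced by $P_s\bar f$. Let $u^s(x,t)$ be its infimum over the curves with $\gamma(t)=x$. Comparison with an agent at rest gives
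\begin{equation}\label{ubound}
0\le u^s(x,t)\le g(x)+\int_t^TP_s\bar f(x,\tau)\,d\tau.
\end{equation}
For fixed $s$ we have $P_s\bar f\in L^{q'}(0,T;C^1(K))$ for every compact $K$, so the classical arguments of optimal control apply. Almost optimal curves starting in a compact set have bounded action, and stay in a compact set. Using the same control from nearby points, we see that $u^s$ is locally Lipschitz in $x$, uniformly in $t$. Dynamic programming then shows that, locally in $x$, $|\partial_tu^s|$ is bounded by an integrable function of $t$. With constant controls it also gives
\begin{equation}\label{sub}
-\partial_tu^s+\frac12|D_\cH u^s|^2\le P_s\bar f\qquad\textrm{a.e.}
\end{equation}

Since $m$ has a density, mollification of $u^s$ shows that the chain rule holds along $\eta$-a.e.\ curve. Thus the function $d^s_t(\gamma):=J^s_t(\gamma)-u^s(\gamma(t),t)$ satisfies
\begin{equation}\label{gap}
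d^s_T(\gamma)=0,\qquad-\partial_t\,d^s_t(\gamma)\ge\frac12\big|\alpha^\gamma(t)+D_\cH u^s(\gamma(t),t)\big|^2.
\end{equation}

We claim that $\int d^s_0\,d\eta\le Cs$. By the symmetry of $P_s$ and \eqref{three},
\begin{equation}\label{upper}
\int u^s(\cdot,0)\,dm_0\le\int J^s_0\,d\eta\le\ell_0+Cs.
\end{equation}
Choose $\nu\in\cP_{m_0}(\Gamma)$ with $\int J^s_0\,d\nu\le\int u^s(\cdot,0)dm_0+s$. For this it is enough to use one almost optimal control on each cell of a fine partition of $\supp m_0$. By \eqref{upper}, the energy of $\nu$ is bounded independently of $s$. Lemma \ref{lem:basic}-(i), applied to $\nu$, gives an Eulerian pair $(P_sm^\nu,b^\nu)$ with bounded density and initial datum $P_sm_0$. Lemmas \ref{lem:repair} and \ref{lem:basic}-(i), together with (H2') and \eqref{weight}, yield
\[
\ell_0-Cs\le\ell(P_sm^\nu,b^\nu)\le\int J^s_0\,d\nu+Cs\le\int u^s(\cdot,0)\,dm_0+Cs.
\]
This inequality and \eqref{upper} prove the claim.

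As $s\to0$, we have $P_s\bar f\to\bar f$ in $L^{q'}_{loc}$ and in $L^1(m\,dx\,dt)$. So the claim and \eqref{gap} imply that
\begin{equation}\label{conv}
u^s(\gamma(t),t)\to J^m_t(\gamma),\qquad D_\cH u^s(\gamma(t),t)\to-\alpha^\gamma(t)\qquad\textrm{in }L^1(\eta\otimes dt).
\end{equation}
By \eqref{ubound}, $u^s$ is bounded in $L^{q'}_{loc}$. Integrating \eqref{sub} on $K\times(0,T)$, we see that $D_\cH u^s$ is bounded in $L^2_{loc}$. Along a sequence, $u^s$ and $D_\cH u^s$ converge weakly to some $u$ and to $D_\cH u$. Inequalities \eqref{ubound} and \eqref{sub} pass to the limit, the latter by convexity. By \eqref{conv}, a further subsequence converges a.e.\ on $\{m>0\}$, and there the pointwise limits agree with the weak ones. This proves \eqref{synth}.
\end{proof}

\appendix
\section{The smoothing operators}\label{app:smooth}
\begin{proof}[Proof of Proposition \ref{prop:smooth}]
\emph{Case (G).} We take $Y:=(\sqrt s\,\xi)\oplus x$ and $R:=I$. The Lebesgue measure is invariant under left and right translations, and $x^{-1}=-x$. Hence
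\[
p_s(x,y)=(4\pi s)^{-n/2}\exp\big(-|y\oplus x^{-1}|^2/4s\big),
\]
which is symmetric. Property (i) is the left invariance of the $X_i$, and (ii) is trivial. Property (iii) holds because $|y\oplus x^{-1}|\le C_K|y-x|$ for $x\in K$ and $|y-x|\le2$.

For (iv), we apply Taylor's formula to $r\mapsto\phi((r\xi)\oplus x)$. The first order term is linear in $\xi$, so it has mean zero. Since $r\mapsto r\xi$ is a one-parameter subgroup,
\[
|P_s\phi(x)-\phi(x)|\le\E\int_0^{\sqrt s}(\sqrt s-r)\,|\xi|^2\,[\phi]_2\big((r\xi)\oplus x\big)\,dr.
\]
The pointwise bound follows from $w(y\oplus x)\le C(1+|y|^2)w(x)$. The $L^q$ bound follows from Minkowski's inequality, the invariance of $dx$ and approximation by smooth functions.

\emph{Case (C).} Property (iii) is the standard lower bound for the heat kernel near the diagonal \cite{LY}. Property (iv) follows from $P_s\phi-\phi=\int_0^sP_r\Delta\phi\,dr$.

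Let $V_1,\dots,V_N$ be the projections on $TM$ of the coordinate vectors of $\R^N$. Then $\Delta=\sum_aV_a^2$; see \cite[Section 3.1]{Hsu}. Since the $V_a$ span $TM$, we can write
\[
(T_{ij})=B_0+2\sum_{a=1}^NB_aV_a
\]
with smooth matrix-valued functions $B_0,\dots,B_N$. Let $\beta$ be an $N$-dimensional Brownian motion, and solve
\[
dY_r=\sqrt2\sum_aV_a(Y_r)\circ d\beta^a_r,\qquad dS_r=S_r\Big(B_0(Y_r)\,dr+\sqrt2\sum_aB_a(Y_r)\,d\beta^a_r\Big),
\]
with $Y_0=x$ and $S_0=I$. The first equation is in the Stratonovich sense and the second in the It\^o sense. The process $Y$ has generator $\Delta$.

By \eqref{comm}, the function $U_r:=D_\cH P_r\phi$ solves
\[
\partial_rU=\Delta U+B_0U+2\sum_aB_aV_aU.
\]
It\^o's formula shows that $S_rU_{s-r}(Y_r)$ is a martingale on $[0,s]$. Hence $D_\cH P_s\phi(x)=\E[S_sD_\cH\phi(Y_s)]$, which is (i) with $Y:=Y_s$ and $R:=S_s^T$.

The coefficients are bounded, so Gronwall's lemma gives $\E|S_r|^2\le C$ for $r\le1$. The equation for $S$ then yields $|\E R-I|\le Cs$ and $\E|R-I|^2\le Cs$. Property (ii) follows from
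\[
|R\alpha|^2=|\alpha|^2+2\alpha\cdot(R-I)\alpha+|(R-I)\alpha|^2.\qedhere
\]
\end{proof}

\section{On the commutation condition}\label{app:ex}
We verify \eqref{comm} for the compact structures of Example \ref{ex:geo}. Call an operator \emph{admissible} if it has the form $\sum_jT_jX_j$ with $T_j$ of order at most one.

(a). The operator $[X_i,\Delta]$ has order at most two and vanishes on constants. Since the $X_j$ span $TM$, every such operator is admissible.

(b). The fields $X_1=\partial_{x_1}-x_2\partial_{x_3}$, $X_2=\partial_{x_2}+x_1\partial_{x_3}$ and $Z=\partial_{x_3}$ descend to the Heisenberg torus. We declare them orthonormal. Then the volume is the Lebesgue measure, $\Delta=X_1^2+X_2^2+Z^2$, and
\[
[X_1,\Delta]=4ZX_2,\qquad[X_2,\Delta]=-4ZX_1.
\]

(c). Let $\cH$ be the contact distribution and let $Z$ be the Reeb field. We extend the metric so that $Z$ is a unit normal to $\cH$, and we embed $M$ isometrically in $\R^N$. Let $X_1,\dots,X_N$ be the projections on $\cH$ of the coordinate vectors. Then $|\alpha^\gamma|$ is the sub-Riemannian speed, and $\Delta=\sum_jX_j^2+Z^2+V$ for some vector field $V$.

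The fields $X_i$ and $[X_i,X_j]=X_iX_j-X_jX_i$ span $TM$, so every vector field is admissible. Up to a vector field,
\[
[X_i,\Delta]=2\sum_j[X_i,X_j]X_j+2Z[X_i,Z].
\]
The Reeb flow preserves $\cH$, so $[X_i,Z]$ is a combination of the $X_j$ with smooth coefficients. Hence $[X_i,\Delta]$ is admissible.

\end{document}
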